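# S=T and the congruence relation as identities of algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu proved that excursion operators and Hecke operators agree on the compactly supported ℓ-adic cohomology of Shimura varieties of Hodge type. We prove that they agree as algebraic cycles. We then prove the congruence relation as an identity of cycles for every Shimura variety of abelian type, at every hyperspecial prime. The relation already holds for the radical of the Hecke polynomial. We deduce the Blasius–Rogawski conjecture on intersection cohomology for abelian type, and its crystalline analogue in the proper case.

## 1. Results

### Notation

Let $(G,X)$ be a Shimura datum of abelian type, of dimension $d$, with Hodge cocharacter $\mu$. Let $p$ be a prime, possibly $2$, such that $G$ has a reductive model over $\mathbb Z_{(p)}$. Let $K=K_pK^p$, with $K_p=G(\mathbb Z_p)$ and $K^p$ sufficiently small.

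Fix a place above $p$ of the reflex field, and a field $\mathbb F_q$, $q=p^n$, containing its residue field. Let $\mathscr S/W(\mathbb F_q)$ be the integral canonical model [Ki1, KM]. Write $\mathrm{Sh}$ for its generic fibre, $S$ for its special fibre, and $F$ for the $q$-Frobenius of $S$. Canonical models are normalized by the Siegel moduli problem, with the standard representation corresponding to $H_1$.

Let $\mathcal H$ be the $\mathbb Q$-valued spherical Hecke algebra at $p$. For $g\in G(\mathbb Q_p)$, the Shimura variety $\mathrm{Sh}_g$ of level $K\cap gKg^{-1}$ has two maps to $\mathrm{Sh}$: the projection $s$, and right translation $t$ by $g$. For $h\in\mathcal H$ put
$$T_h=\sum_{K_pgK_p}h(g)\,(s,t)_*[\mathrm{Sh}_g].$$
Let $\overline T_h$ be its specialization, that is, the special fibre with multiplicities of its closure in $\mathscr S\times\mathscr S$. For $Q=\sum a_iy^i\in\mathcal H[y]$ put
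$$Q(F)=\sum_i(1\times F^i)_*\overline T_{a_i}\ \in Z_d(S\times S)_{\mathbb Q}.$$
Here $Z_d$ is the group of $d$-cycles, with no equivalence relation imposed.

Fix a Borel pair of $G_{\mathbb Z_p}$, with unipotent radical $N$, cocharacter lattice $X_*$, Frobenius $\sigma$ and half-sum of positive roots $\rho$. Put $\tau=\sigma^{-1}$. After adjoining $\sqrt p$, the Satake transform
$$h\mapsto\sum_{\nu\in X_*^\sigma}p^{-\langle\rho,\nu\rangle}\Big(\int_{N(\mathbb Q_p)}h(\nu(p)u)\,du\Big)e^\nu$$
identifies $\mathcal H$ with the ring of $\hat G$-invariant functions on $\hat G\tau$, restricted to $\hat T\tau$. This ring is spanned by the characters $\chi_V$ of representations $V$ of ${}^LG$. Let $h_V$ correspond to $\chi_V$, and put $T_V=T_{h_V}$.

Let $\lambda$ be the dominant conjugate of $-\mu$. Let $U$ be the irreducible representation of $\hat G\rtimes\langle\tau^n\rangle$ of highest weight $\lambda$, with $\tau^n$ trivial on the highest weight line. The *Hecke polynomial* is
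$$H(y)=\det(y-q^{d/2}x^n\mid U)=\prod_O\big(y^{|O|}-q^{|O|d/2}e^{N(O)}\big),\qquad x\in\hat G\tau.\tag{1}$$
Here $O$ runs over the $\sigma^n$-orbits of weights of $U$, and $N(O)=\sum_{\nu\in O}\sum_{j=0}^{n-1}\sigma^j\nu$. It lies in $\mathcal H[y]$; see [We] and [Le1, §2], whose sign convention for $\mu$ we follow.

Let $M$ be the monic squarefree polynomial with the same roots as $H$. Since $\mathcal H$ is a normal domain, $M\in\mathcal H[y]$.

### Statements

**Theorem A.** *For every $(G,X)$ of abelian type and every $p$ as above,*
$$M(F)=0\quad\text{and}\quad H(F)=0\qquad\text{in }Z_d(S\times S)_{\mathbb Q}.$$

The polynomial $M$ can be much smaller than $H$. For a $g$-dimensional Hilbert modular variety at an inert prime, with $q=p$, we have $\deg H=2^g$ and $\deg M=g^2-g+2$.

**Theorem B.** *Let $(G,X)$ be of Hodge type and let $V$ be a representation of ${}^LG$. As a cohomological correspondence on the space of $p$-isogenies in characteristic $p$, the excursion correspondence $S_V$ is the class of the specialization of the cycle $T_V$.*

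**Theorem C.** *Let $(G,X)$ be of abelian type.*

1. *For $\ell\ne p$, the intersection cohomology $IH^*(\mathrm{Sh}^{\min}_{\overline{\mathbb Q}_p},\mathbb Q_\ell)$ is unramified, and geometric Frobenius satisfies $M(\mathrm{Frob})=0$.*
2. *If $\mathscr S$ is proper, then $M(\varphi^n)=0$ on $D_{\rm cris}\big(H^*(\mathrm{Sh}_{\overline{\mathbb Q}_p},\mathbb Q_p)\big)$.*

As in [Ne], it follows that Frobenius is semisimple on every $\mathcal H$-eigenspace where the discriminant of $M$ is nonzero. The discriminant of $H$ can vanish identically, whereas that of $M$ never does.

### Previous results

*On cohomology.* Wu [Wu] proved the conjecture of Xiao–Zhu [XZ1] that $S_V=T_V$ on $H_c^*(S_{\overline{\mathbb F}_p},\overline{\mathbb Q}_\ell)$ for Hodge type. Using [XZ2], he deduced $H(\mathrm{Frob})=0$ there. Yang–Zhu [YZ] extended $S=T$ to Iwahori level.

After [DHKZ1] and [vdH], Daniels–van Hoften–Kim–Zhang [DHKZ2] proved the relation on ordinary and compactly supported cohomology for abelian type, for $\ell\neq p$, also at Iwahori level. Caraiani–Hamann–Zhang [CHZ] treat intersection cohomology for PEL types A and C at Iwahori level. They credit the hyperspecial Hodge type case to [Wu].

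*On cycles.* The cycle form of the conjecture of Blasius–Rogawski [BR] is stronger than the cohomological one; see [Zh2, §3.2]. Cases were proved by Faltings–Chai [FC], Wedhorn [We], Bültel [Bü], Bültel–Wedhorn [BW], Koskivirta [Ko] and Li [Li].

The most general result I know is Lee's [Le1, Theorem 1.3]. It assumes Hodge type and $p>2$. It also assumes either that the variety is Hilbert–Blumenthal with $p$ inert, or that every unramified Newton class satisfies a Hodge–Newton decomposability condition. Lee [Le2] also treats abelian type at suitably split primes.

*What is new.* Theorem A removes these hypotheses and replaces $H$ by $M$. Theorem B implies Wu's main theorem by passing to cohomology. Theorem C(1) goes beyond Hodge type, and C(2) concerns $\ell=p$. We do not treat non-abelian type or non-hyperspecial level.

The excursion formalism in §3 and the computation in Proposition 4.2 follow ideas of V. Lafforgue [La], Xiao–Zhu [XZ1, XZ2] and Wu. We give proofs in a form that keeps track of supports. Unique extension of correspondences from the generic fibre is also used in [YZ].

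## 2. The space of isogenies

In §§2–5 the datum is of Hodge type. Put $k=\overline{\mathbb F}_p$, and base change all special fibres to $k$. We pass to perfections freely, but we take fundamental classes only on schemes of finite type. Fix $\ell\ne p$, put $L=\mathbb Q_\ell(\sqrt p)$ and $\Lambda=\mathcal O_L$, and trivialize Tate twists.

For a modification of $G$-torsors along a divisor $\xi=0$, write $\mathrm{inv}(P,P')=\nu$ if $P'=\nu(\xi)P$ in a suitable trivialization. Let $\mathrm{Gr}^W$ be the Witt vector affine Grassmannian.

We use four known facts.

**(H1)** $\mathscr S$ is smooth, and finite over a Siegel moduli scheme with good reduction [Ki1, KM]. Let $A$ be the resulting abelian scheme.

**(H2)** For an integral perfectoid ring $R$ over $\mathscr S$, the covariant Breuil–Kisin–Fargues module of $A[p^\infty]$ carries functorial $\varphi$-invariant tensors. They recover the crystalline tensors in characteristic $p$ and the étale tensors in characteristic $0$. After twisting by $\varphi^{-1}$, the tensor-preserving frames form a $G$-torsor $P$ on $W(R^\flat)$, with $\mathrm{inv}(P,\varphi^*P)=\lambda$ along the untilt. See [Wu, §7] and [PR, §4].

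**(H3)** Two points of $S(k)$ with the same Siegel image and the same crystalline tensors are equal [Ki2, Corollary 1.3.11]. This includes $p=2$. Indeed, these data determine the image of the formal neighbourhood in the Siegel deformation space [KM, MY], and the Siegel map is an embedding on generic fibres.

**(H4)** Let $G^{(m)}$ be the perfect group with points $G(W_m(k))$. For each $m$ there are perfectly smooth maps $S\leftarrow S'\to G^{(m)}$, the first surjective, with the following property. At each point of $S'(k)$, the Frobenius of $P$ can be written $\beta\lambda(p)\sigma$, where $\beta\in G(W(k))$ lifts the image of the point in $G^{(m)}$.

Fact (H4) expresses smoothness of the map from $S$ to the stack of $m$-truncated displays, which is a quotient of $G^{(m)}$. That map is smooth because $S$ is smooth over the stack of truncated apertures [MY, §1.4], which is a gerbe over truncated displays [Dr].

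### The spaces

Let $C$ be a completed algebraic closure of $W(k)[1/p]$. Let $\mathcal X$ be the v-sheaf of the $p$-adic completion of $\mathscr S_{\mathcal O_C}$. It has an open generic fibre $\mathcal X_\eta$ and a closed special fibre $\mathcal X_s=S^\diamond$.

A perfectoid point $T\to\mathcal X$ gives two divisors on $\mathcal Y_T=\mathcal Y_{[0,\infty)}(T)$: the untilt, denoted $\infty$, and the divisor $p=0$, denoted $0$. It also gives a torsor $P$, identified with $\varphi^*P$ away from $\infty$.

Let $\mathrm{Gr}\to\mathcal X$ classify modifications $P_0$ of $P$ at $0$. It is a twisted form of $\mathrm{Gr}^W$, so it is ind-proper. Both $P_0$ and $\varphi^*P_0$ are identified with $P$ away from $\infty$ and $0$. Let $\mathcal I\subset\mathrm{Gr}$ be the closed locus where $\varphi^*P_0$ is a modification of $P_0$ of type $\lambda$ at $\infty$ alone.

The generic fibre $\mathcal I_\eta$ classifies $\varphi$-invariant lattices at $0$. It is therefore the $G(\mathbb Q_p)/K_p$-bundle associated with the Tate module.

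The special fibre is $I^\diamond$, where $I\to S$ is an ind-proper perfect scheme. Over a point with Frobenius $b\sigma$, its fibre is
$$\{g\in\mathrm{Gr}^W:\ \mathrm{inv}(g,b\sigma(g))=\lambda\}.$$
On the special fibre of $\mathrm{Gr}$ define $\Phi(P_0)=\varphi^*P_0$, that is, $g\mapsto b\sigma(g)$. Then $\Phi^n$ preserves $I$.

Let $\mathscr T_g$ be the normalization of $\mathscr S\times\mathscr S$ in $\mathrm{Sh}_g$. It is flat of relative dimension $d$.

**Lemma 2.1.** *The maps $s,t:\mathscr T_g\to\mathscr S$ are proper. The torsor $t^*P$ defines a map $\iota_g:\mathscr T_g^\diamond\to\mathcal I$ over $s$, whose special fibre comes from a map $\mathscr T_{g,k}\to I$. The maps $\iota_g$ identify $\coprod_{K_pgK_p}\mathscr T^\diamond_{g,\eta}$ with $\mathcal I_\eta$.*

*Proof.* Properness follows from (H1) and the valuative criterion, because good reduction is invariant under isogeny.

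The tautological $p$-power quasi-isogeny between $s^*A$ and $t^*A$ extends over the normal scheme $\mathscr T_g$ [FC, I.2.7]. We claim that it preserves the tensors of (H2). This can be checked at geometric points. In characteristic $0$ it follows from preservation of the étale tensors. By flatness, every point in characteristic $p$ is, after a field extension, the specialization of a point over a perfectoid valuation ring of mixed characteristic. The equality of tensors specializes.

This defines $\iota_g$. The last assertion is the description of $\mathrm{Sh}_g$ by lattices in the rational Tate module. ∎

For $p>2$, the next bound can also be obtained from Newton strata, as in [Le1].

**Proposition 2.2.** $\dim I\le d$.

*Proof.* Fix a Schubert cell $\mathrm{Gr}^W_\nu$. For $m$ large, the scheme
$$Z=\{(\beta_1,\beta_2,g)\in (G^{(m)})^2\times\mathrm{Gr}^W_\nu:\ \mathrm{inv}(g,\beta_1\lambda(p)\beta_2\sigma(g))=\lambda\}$$
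is well defined. Fix $g$, and consider the points $g_1=\beta_1\lambda(p)$ and $g_2=\beta_1\lambda(p)\beta_2\sigma(g)$ of $\mathrm{Gr}^W$.

The chain $1,g_1,g_2,g$ has relative positions $\lambda,\sigma\nu,-w_0\lambda$. By semismallness of convolution [Zh1, §2.1], such chains form a space of dimension at most
$$\langle\rho,\lambda+\sigma\nu-w_0\lambda-\nu\rangle=d.$$
Given the chain, $\beta_1$ lies in a coset of codimension $d$. Given $\beta_1$ as well, $\beta_2$ lies in a coset of codimension $\langle2\rho,\nu\rangle=\dim\mathrm{Gr}^W_\nu$. Letting $g$ vary gives $\dim Z\le2\dim G^{(m)}$.

Hence the locus in $(G^{(m)})^2$ where the fibre of $Z$ has dimension at least $e$ has codimension at least $e$.

Now change the trivialization in (H4) by an element $a$. This replaces $\beta\lambda(p)$ by $a^{-1}\beta\lambda(p)\sigma(a)$. The map $(\beta,a)\mapsto(a^{-1}\beta,\sigma(a))$ is an automorphism of $(G^{(m)})^2$, so we obtain perfectly smooth maps
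$$S\leftarrow S'\times G^{(m)}\to(G^{(m)})^2.$$
Along them, the $\nu$-stratum of $I$ and the scheme $Z$ have the same fibres. The codimension bound therefore holds on $S$, and the stratum has dimension at most $d$. ∎

## 3. Excursion operators

For a small v-stack $Z$, let $D(Z)$ be $D_{\text{ét}}(Z,\Lambda)$ [Sc] with its Hom groups tensored with $L$. All functors are derived.

### Geometric Satake

Let $P_0,P_1$ be $G$-torsors on $\mathcal Y_T$, identified meromorphically away from $\infty$ and $0$. Geometric Satake attaches a complex $\mathcal K_E(P_0,P_1)$ on $T$ to each representation $E$ of $\hat G\times\hat G$. See [FS, Chapter VI], and [Wu, Theorem 3.3] for the integral form.

We abbreviate $1\boxtimes V$ to $V$. We write ${}^\tau V$ for the space $V$ with $g$ acting through $\tau^{-1}(g)$. We use the following properties.

**(S1)** The functor $E\mapsto\mathcal K_E$ is linear and monoidal. Thus pushing forward $\mathcal K_E(P_0,P_1)\otimes\mathcal K_{E'}(P_1,P_2)$ along the choice of $P_1$ gives $\mathcal K_{E\otimes E'}(P_0,P_2)$.

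**(S2)** The complex $\mathcal K_{U\boxtimes1}$ is $\Lambda[d]$ on the locus of modifications of type $\lambda$ at $\infty$ alone, extended by zero. The complex $\mathcal K_V$ is supported on modifications at $0$ alone. There, $V\mapsto\mathcal K_V$ is the analytification of the Satake equivalence for $\mathrm{Gr}^W$.

**(S3)** Where $\infty=0$, the monoidal functor $\mathcal K$ factors through restriction to the diagonal $\hat G$. Where the two divisors are disjoint, $\mathcal K_{U\boxtimes V}$ is the tensor product of the two one-leg sheaves. This factorization respects convolution, except that moving $V$ past $U$ introduces a parity sign. That sign is the action on $V$ of a fixed central element $z\in\{1,(2\rho)(-1)\}$.

**(S4)** There is a monoidal natural isomorphism
$$u_V:\mathcal K_V(\varphi^*P_0,\varphi^*P_1)\simeq\mathcal K_{{}^\tau V}(P_0,P_1).$$
If $V$ is a representation of ${}^LG$, composing with $\tau:{}^\tau V\to V$ gives a Weil sheaf on $\mathrm{Gr}^W$ with trace function $h_V$. This is the compatibility of geometric and classical Satake [XZ1, §§3.4–3.5; FS, VI.11]. The half Tate twist and the sign coming from the perverse shift are included in $u_V$.

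### Partial Frobenius

If $Z=\varinjlim Z_i$ is ind-proper over $\mathcal X$, write $\Gamma(Z,\mathcal K)$ for the pro-object of $D(\mathcal X)$ formed by the pushforwards of the complexes $\mathcal K|_{Z_i}$. Its formation commutes with base change. Put
$$\mathbb F(E)=\Gamma\big(\mathrm{Gr},\mathcal K_E(P_0,\varphi^*P_0)\big).$$
By (S2), $\mathbb F(U\boxtimes1)=\Gamma(\mathcal I,\Lambda)[d]$. We suppress this shift.

On $\mathrm{Gr}\times_{\mathcal X}\mathrm{Gr}$, the map $z\,u_V$ and the exchange of tensor factors give an isomorphism
$$\mathcal K_E(P_1,\varphi^*P_0)\otimes\mathcal K_V(\varphi^*P_0,\varphi^*P_1)\simeq\mathcal K_{{}^\tau V}(P_0,P_1)\otimes\mathcal K_E(P_1,\varphi^*P_0).\tag{2}$$
Its support is proper over both factors. Since $\varphi$ is an automorphism of $\mathcal Y_T$, choosing $P_0$ is the same as choosing a modification $\varphi^*P_0$ of $\varphi^*P_1$ at $0$.

Apply $\Gamma$ to (2), first forgetting $P_0$ on the left and $P_1$ on the right. By (S1), we obtain an isomorphism
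$$c_{E,V}:\mathbb F(E\otimes V)\simeq\mathbb F({}^\tau V\otimes E),$$
natural in $E$ and $V$. It satisfies
$$c_{E,1}=\mathrm{id},\qquad c_{E,V\otimes V'}=c_{{}^\tau V'\otimes E,V}\circ c_{E\otimes V,V'}.\tag{3}$$
Indeed, on the triple product of $\mathrm{Gr}$, both sides of the second identity come from the same permutation of three factors, together with $zu_V\otimes zu_{V'}$.

For a representation $V$ of ${}^LG$, the *excursion operator* is the composite of creation, partial Frobenius and annihilation:
$$S_V:\ \mathbb F(U\boxtimes1)\to\mathbb F(U\boxtimes(V^*\otimes V))\xrightarrow{c}\mathbb F(U\boxtimes({}^\tau V\otimes V^*))\to\mathbb F(U\boxtimes1).$$
The last map is induced by $v\otimes v^*\mapsto v^*(\tau v)$.

### The special fibre

Over $\mathcal X_s$, property (S3) makes $\mathbb F$ a functor on $\mathrm{Rep}\,\hat G$, with natural isomorphisms $c_{W,V}$ satisfying (3). The next lemma is the mechanism of [XZ1, Theorem 6.0.1].

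**Lemma 3.1.** *Over $\mathcal X_s$, each conjugation-equivariant regular map $f:\hat G\tau\to\mathrm{Hom}(W,W')$ defines a morphism $\mathbb F(f):\mathbb F(W)\to\mathbb F(W')$. This assignment is linear, respects composition, and extends $\mathbb F$ on constant maps. Moreover:*

1. $\mathbb F(\chi_V\cdot\mathrm{id}_U)=S_V$.
2. *For $\gamma_W(\tau g)=(g:W\to{}^\tau W)$, we have $\mathbb F(\gamma_W)=c_{1,W}$.*

*Proof.* For $a\in\mathrm{Hom}_{\hat G}({}^\tau V\otimes W\otimes V^*,W')$ and dual bases $e_i,e_i^*$ of $V,V^*$, put
$$f_{V,a}(\tau g)(w)=\sum_i a(ge_i\otimes w\otimes e_i^*),\qquad \langle V,a\rangle=\mathbb F(a)\circ c_{W\otimes V^*,V}\circ\mathbb F(1\otimes\mathrm{coev}).$$
By Peter–Weyl, every $f$ is uniquely a finite sum $\sum f_{V,a_V}$ over irreducible $V$. Define $\mathbb F(f)=\sum\langle V,a_V\rangle$. Naturality of $c$ and semisimplicity give $\mathbb F(f_{V,a})=\langle V,a\rangle$ for every $V$.

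For composable data $(V,a)$ and $(V',a')$, put $a''=a'\circ(1\otimes a\otimes1)$. Then $f_{V',a'}f_{V,a}=f_{V'\otimes V,a''}$. Naturality and (3) give $\langle V',a'\rangle\langle V,a\rangle=\langle V'\otimes V,a''\rangle$. So composition is respected.

For assertion 1, take $a(v\otimes w\otimes v^*)=v^*(\tau v)w$. For assertion 2, take $V=W$ and $a=1\otimes\mathrm{ev}$. By naturality,
$$\langle W,a\rangle=c_{1,W}\circ\mathbb F\big((\mathrm{ev}\otimes1)(1\otimes\mathrm{coev})\big)=c_{1,W}.\qquad∎$$

**Lemma 3.2.** *There is $\alpha\in L^\times$ such that $\mathbb F(q^{d/2}x^n|_U)=\alpha\,(\Phi^n)^*$ on $\Gamma(\mathcal I_s,\Lambda)$.*

*Proof.* The map $x\mapsto x^n|_U$ is the composite of $n$ maps $\gamma$ and the constant isomorphism $\tau^n:{}^{\tau^n}U\to U$.

Let $W$ be one of the twists of $U$. For $E=1$ and $V=W$, the complexes in (2) are supported on the graph $P_1=\Phi(P_0)$. Since $W$ is minuscule, $u_W$ comes from an isomorphism of shifted constant sheaves of rank one on a connected Schubert variety. It is therefore a scalar. Hence $c_{1,W}$ is a nonzero scalar times $\Phi^*$. Apply Lemma 3.1. ∎

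We show in §5 that $\alpha=1$.

## 4. Proof of Theorem B

**Lemma 4.1.**

1. *For every $\mathcal K\in D(\mathcal X)$, restriction $\mathrm{Hom}(\mathcal K,\Lambda)\to\mathrm{Hom}(\mathcal K_\eta,\Lambda)$ is bijective.*
2. *Analytification $D^b_c(S,\Lambda)\otimes L\to D(\mathcal X_s)$ is faithful.*

*Proof.* We may work modulo powers of $\ell$.

For the first assertion we need $j_*\Lambda=\Lambda$, where $j:\mathcal X_\eta\to\mathcal X$. The map $\mathcal X\to\mathrm{Spd}\,\mathcal O_C$ is cohomologically smooth, being locally étale over a relative ball. Smooth base change [Sc, §23] reduces us to $j:\mathrm{Spd}\,C^\flat\to\mathrm{Spd}\,\mathcal O_{C^\flat}$.

We may also pull back along the cohomologically smooth cover $\mathrm{Spd}\,k((w))\to\mathrm{Spd}\,k$. Write $C^\flat$ as a completed algebraic closure of $k((\varpi))$. The target of $j$ becomes the inverse limit of open unit discs over $k((w))$, whose coordinates are uniformizers of the finite extensions of $k((\varpi))$. The image of $j$ is the complement of the origin.

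At each finite level, the locus $r\le|\varpi|\le r'$ is an annulus. The transition maps multiply its geometric $H^1$ by the ramification index, so the limit annulus is geometrically acyclic. Letting $r\to0$ shows that punctured discs about the origin in the limit are acyclic too. Thus the stalk of $j_*\Lambda$ at the origin is $\Lambda$.

For the second assertion, pull back further to the rigid generic fibre of the constant formal scheme $S\widehat\otimes_k\mathcal O_{C^\flat}$, and push forward along specialization to $S$. By [Hu, Theorem 3.5.13], the composite functor computes nearby cycles of a constant family. It is therefore naturally the identity. So analytification has a left inverse. ∎

### Cycle classes

For a proper map $\pi:Z\to S$, duality on the smooth variety $S$ gives
$$\mathrm{Hom}(\pi_*\Lambda,\Lambda)\otimes L=H^{BM}_{2d}(Z,L).$$
Proper pushforward of classes corresponds to precomposition with pullback. If $\dim Z\le d$, this space has a basis indexed by the $d$-dimensional components of $Z$. For $I$ we take the colimit over bounded closed subschemes. By Proposition 2.2, $H^{BM}_{2d}(I,L)$ is thus a space of cycles.

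The trace map of the flat family $\mathscr T_g$ [SGA4, XVIII.2.9] and smoothness of $\mathscr S$ give a morphism $s_*\Lambda\to\Lambda$, compatible with base change. On the generic fibre it is the trace of a finite étale map. On the special fibre it is the fundamental class of $\mathscr T_{g,k}$, with multiplicities.

Analytification commutes with proper pushforward [Sc, §27]. Precomposing with $\iota_g^*$ and summing with weights $h(g)$ therefore gives
$$[h]:\Gamma(\mathcal I,\Lambda)\to\Lambda.$$
At a geometric point of $\mathcal X_\eta$, it sends a function $f$ on $G(\mathbb Q_p)/K_p$ to $\sum h(g)f(g)$. Its special fibre is the analytification of
$$[h]_s=\sum_{K_pgK_p}h(g)\,\iota_{g*}[\mathscr T_{g,k}]\in H^{BM}_{2d}(I,L).$$

Let $\varepsilon:\Gamma(\mathcal I,\Lambda)\to\Lambda$ be restriction to the section $P_0=P$. The morphism $\varepsilon S_V$ is the excursion operator viewed as a cohomological correspondence on $\mathcal I$.

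**Proposition 4.2.** *We have $\varepsilon S_V=[h_V]$ on $\mathcal X$.*

*Proof.* By Lemma 4.1 it suffices to work on $\mathcal X_\eta$. There both sides are maps of local systems, so we may pass to a geometric point of rank one.

By Lang's theorem, $P$ has a $\varphi$-invariant trivialization at $0$. Then $\mathrm{Gr}$ becomes $\mathrm{Gr}^W$, and $\varphi^*$ becomes its Frobenius $\mathrm{Fr}$.

Modifications at $0$ change nothing at $\infty$. By (S3), the leg $U$ therefore contributes a constant invertible factor, which we cancel. The sign in (S3) cancels the $z$ in (2). What remains is the analytification of the construction with $U=1$ on $\mathrm{Gr}^W$.

Put $\mathcal A=\mathcal K_V(1,-)$ and $\mathcal B=\mathcal K_{V^*}(-,1)$. Restricting the middle variable in coevaluation to $1$, and the outer variables in evaluation to $1$, gives maps
$$\delta:\Delta_*\Lambda\to\mathcal B\boxtimes\mathcal A,\qquad e:R\Gamma(\mathcal A\otimes\mathcal B)\to\Lambda.$$
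Restrict one outer variable to $1$ in each of the two triangle identities for $V$. Evaluation takes values in a sheaf supported on the diagonal, so the results are the triangle identities for $(\delta,e)$.

The Verdier dual $\mathbb D\mathcal A$, with its canonical maps, satisfies the same identities [LZ; FS, IV.2.23]. By uniqueness of adjoints, $\mathcal B=\mathbb D\mathcal A$, and $\delta,e$ are the canonical maps.

Now restrict (2) to $P_0=1$. This expresses $\varepsilon S_V$ as
$$R\Gamma(\mathrm{Gr}^W(\mathbb F_p),\Lambda)\xrightarrow{(1,\mathrm{Fr})^*\delta}R\Gamma(\mathcal B\otimes\mathrm{Fr}^*\mathcal A)\longrightarrow R\Gamma(\mathcal A\otimes\mathcal B)\xrightarrow{e}\Lambda,$$
where the middle map is the Weil structure followed by the exchange of factors. This composite is by definition the Lefschetz–Verdier trace class of $\mathrm{Fr}^*\mathcal A\to\mathcal A$ [LZ].

Compute it on a finite type model of the support of $\mathcal A$. Frobenius is contracting at its fixed points, so each local term is the trace on the stalk [Va, Theorem 2.1.3]. By (S4), the local term at $g$ is $h_V(g)$. ∎

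Restricting to $\mathcal X_s$ and using the second part of Lemma 4.1 proves Theorem B.

The theorem also holds in the exact normalization of [XZ1, Wu], without any comparison of conventions. In [Wu, §7] there is an integral correspondence whose generic fibre is $T_V$ and whose special fibre is the analytification of the Xiao–Zhu correspondence. Apply Lemma 4.1 to its difference with the class of the flat closure of $T_V$.

## 5. Proof of Theorem A for Hodge type

Let $Q=\sum a_iy^i$ be $M$ or $H$.

**Step 1: a relation on $I$.** For $x\in\hat T\tau$, the operator $q^{d/2}x^n$ on $U$ is semisimple, and its eigenvalues are roots of the specialization $Q_x$. The conjugates of $\hat T\tau$ are dense in $\hat G\tau$. Hence $Q_x(q^{d/2}x^n)=0$ for all $x\in\hat G\tau$.

Apply Lemmas 3.1 and 3.2 to this identity, and compose with $\varepsilon$. By Proposition 4.2 and linearity, $\varepsilon\,\mathbb F(a_i\cdot\mathrm{id}_U)=[a_i]$ on $\mathcal X_s$. Faithfulness of analytification gives
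$$\sum_i\alpha^i\,(\Phi^{ni})_*[a_i]_s=0\quad\text{in }H^{BM}_{2d}(I,L).\tag{4}$$

**Step 2: passage to $S\times S$.** For the finitely many relevant $i$ and $g$, consider the proper maps
$$\theta_{i,g}=(\Phi^{ni}\iota_g,\ F^it):\mathscr T_{g,k}\to I\times S.$$
Let $Z$ be the union of their images. We claim that the proper map $Z\to I$ is injective on $k$-points.

For $w\in\mathscr T_g(k)$, compose the tautological quasi-isogeny with the $q^i$-Frobenius isogeny. We obtain a $p$-power quasi-isogeny $A_{s(w)}\to A_{F^it(w)}$. It preserves the level structure, the crystalline tensors, and the polarization up to a scalar. The lattice it defines is $\Phi^{ni}\iota_g(w)$.

If two such quasi-isogenies define the same point of $I$, their quotient is an isomorphism on $p$-divisible groups. It is then an isomorphism of abelian varieties respecting all the structures. By (H3) the two targets are the same point of $S$. This proves the claim.

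Since $\dim I\le d$, it follows that $\dim Z\le d$ and that $H^{BM}_{2d}(Z,L)\to H^{BM}_{2d}(I,L)$ is injective. So (4) gives
$$\sum_{i,g}\alpha^ia_i(g)\,\theta_{i,g*}[\mathscr T_{g,k}]=0\quad\text{on }Z.$$
Push this forward to the image of $Z$ in $S\times S$. That image is closed of dimension at most $d$, so its $H^{BM}_{2d}$ is its group of $d$-cycles. Specialization of cycles commutes with proper pushforward. Therefore
$$\sum_i\alpha^i(1\times F^i)_*\overline T_{a_i}=0\quad\text{in }Z_d(S\times S)_L.\tag{5}$$

**Step 3: $\alpha=1$.** Put $\deg h=\sum_{g\in G(\mathbb Q_p)/K_p}h(g)$. Both projections send $\overline T_h$ to $\deg(h)[S]$, and $F_*[S]=q^d[S]$.

Let $H_0\in\mathbb Q[y]$ be obtained by applying $\deg$ to the coefficients of $H$. Pushing (5) forward to the two factors, with $Q=H$, shows that both $\alpha$ and $q^d\alpha$ are roots of $H_0$.

Under the Satake transform, $\deg$ is the substitution $e^\nu\mapsto p^{\langle\rho,\nu\rangle}$. By (1), the roots of $H_0$ are the numbers
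$$\zeta\,q^{d/2+\langle\rho,\nu\rangle},\qquad\nu\in O,\quad\zeta^{|O|}=1.$$
Their complex absolute values lie in $[1,q^d]$, so $|\alpha|=1$. Only the antidominant weight gives absolute value $1$, and it is fixed by $\sigma^n$. Hence $\alpha=1$, and (5) says that $Q(F)=0$. ∎

## 6. Proof of Theorem A for abelian type

Let $Q$ be $M$ or $H$, and write $D_G=Q(F)$, over $k$. We use these standard facts from [De, §2], [Ki1, §§2.2, 3.3–3.4] and [KM].

- A morphism of unramified data that is an isomorphism on adjoint data induces finite étale maps of integral models.
- If it is also an isomorphism on derived groups, it identifies connected components of the towers over $K^p$.
- The group $G(\mathbb A_f^p)$ acts transitively on the components of the tower.
- The group $\pi_1(G)^\sigma$ acts on the set of components. An element $g\in G(\mathbb Q_p)$ moves components by its Kottwitz invariant. By the reciprocity law, $F$ moves them by the class $\kappa_0$ of $\sum_{j<n}\sigma^j\lambda$.

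**Homogeneity.** Grade $\mathcal H$ by the Kottwitz invariant, and give $y$ degree $\kappa_0$. By (1), $H$ is homogeneous, and hence so is its radical $M$. Thus all terms of $D_G$ move components by one and the same permutation.

**Functoriality.** Let $f:(G,X)\to(G',X')$ be a morphism of unramified data that is an isomorphism on adjoint data. A change of $K^p$ is allowed. We claim that
$$(1\times f)_*D_G=(f\times1)^*D_{G'}.\tag{6}$$

The map $f$ identifies each connected component of the Witt vector Grassmannian of $G$ with one for $G'$, respecting Schubert cells and $N$-orbits. So summation over the fibres of $G(\mathbb Q_p)/K_p\to G'(\mathbb Q_p)/K'_p$ defines a map $f_*:\mathcal H\to\mathcal H'$, given on Satake transforms by $e^\nu\mapsto e^{f\nu}$. By (1), $f_*H=H'$.

The roots of $H$ are $\zeta q^{d/2}e^{n\bar\nu}$, where $\bar\nu$ is the $\sigma$-average of a weight. Since $f$ is injective on the span of the coroots, distinct roots remain distinct. Thus $f_*M=M'$ as well.

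On generic fibres, $(1\times f)_*T_h=(f\times1)^*T_{f_*h}$ by definition. Specialization commutes with finite pushforward and étale pullback, and $f$ commutes with $F$. This proves (6).

**Auxiliary data.** There is a Hodge type datum $(G_1,X_1)$, unramified at $p$, with the following properties. A central isogeny $G_1^{\rm der}\to G^{\rm der}$ identifies the adjoint data, and the local reflex field of $(G_1,X_1)$ is contained in that of $(G,X)$. This is the existence of "nice liftings" in [KSZ, §6].

After conjugating by $G^{\rm ad}(\mathbb Z_{(p)})$, we may assume that $X_1$ and $X$ share a component of $X^{\rm ad}$. Then $G_2=(G_1\times_{G^{\rm ad}}G)^\circ$ carries an unramified Shimura datum with morphisms
$$G_1\xleftarrow{\,f\,}G_2\longrightarrow G,$$
and $f$ is an isomorphism on derived groups. All three integral models are defined over $W(\mathbb F_q)$. By §5, $D_{G_1}=0$.

**From $G_1$ to $G_2$.** Fix a special fibre $S_2$ for $G_2$ and a component $S_2^+$. The connected towers for $G_1$ and $G_2$ agree. So there are a change of level $r:S_2'\to S_2$, a component $S^+$ of $S_2'$ above $S_2^+$, and a level for $G_1$, such that $r|_{S^+}$ factors through $f|_{S^+}$.

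By homogeneity there is a component $S^-$ of $S'_2$ such that $D^-=D_{G_2}|_{S^-\times S_2'}$ is supported on $S^-\times S^+$. By (6), $(1\times f)_*D^-=0$. Hence $(1\times r)_*D^-=0$.

Applying (6) to $r$ shows that $D_{G_2}$ vanishes on $r(S^-)\times S_2$. As $S_2^+$ varies, $r(S^-)$ runs over all components. Thus $D_{G_2}=0$.

**From $G_2$ to $G$.** By (6), at every level $D_G$ vanishes over the components in the image of the variety for $G_2$. The cycles $D_G$ are equivariant under $G(\mathbb A_f^p)$, which is transitive on components. Hence $D_G=0$. ∎

## 7. Proof of Theorem C

### The crystalline statement

The crystalline comparison theorem identifies $D_{\rm cris}$ with $H^*_{\rm dR}(\mathrm{Sh})=H^*_{\rm cris}(S/W(\mathbb F_q))[1/p]$, compatibly with Hecke operators. The de Rham class of $T_h$ is the crystalline class of $\overline T_h$ [GM], and $F^*=\varphi^n$. So part 2 follows from Theorem A.

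### Intersection cohomology for Hodge type

We use the following results of Madapusi [Ma, Theorems 1–3]. There is a smooth projective toroidal compactification with relative normal crossings boundary. It carries a semi-abelian scheme extending $A$, and maps to a projective model $\mathscr S^{\min}$.

Each stratum of $S^{\min}$ is a finite quotient of the special fibre $S_a$ of a hyperspecial Hodge type Shimura variety. Write $r_a$ for the quotient map and $d_a=\dim S_a$. Each toroidal stratum above it is a torus torsor over an abelian scheme torsor over $S_a$. The abelian part of the semi-abelian scheme along it comes from $S_a$.

**Lemma 7.1.** *Let $W\subset S_a\times S_b$ be closed. Suppose that at every geometric point of $W$ the two abelian varieties are isogenous. Then $2\dim W\le d_a+d_b$.*

*Proof.* We may assume that $W$ is irreducible. Let $W_a,W_b$ be the closures of its images, and let $(x,y)$ be a geometric generic point. The fibre over $y$ contains an irreducible subvariety $Y\ni x$ of $S_a$, of dimension $e=\dim W-\dim W_b$.

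Over a finite normal cover $Y'$ of $Y$, the abelian scheme is isogenous to the constant family $A_x$. Normalize the quasi-isogeny to be the identity at a point above $x$. It preserves the tensors, because $\varphi$-invariant sections of a constant isocrystal on a connected perfect scheme are constant. It therefore defines a map from $Y'$ to the fibre over $x$ of the isogeny space $I_a$ of $S_a$.

This map is quasi-finite. Indeed, along a connected component of a fibre, the family is constant up to prime-to-$p$ isogeny. By rigidity, so are its polarization and level structure. The component thus maps to a point of the Siegel variety, over which $S_a$ is finite.

Proposition 2.2 now gives
$$\dim W_a+\dim W-\dim W_b\le d_a.$$
Add the same inequality with $a$ and $b$ exchanged. ∎

Let $\mathrm{IC}$ denote the perverse intersection complex of $S^{\min}$.

**Lemma 7.2.** *Let $Z\subset(S^{\min}\times S^{\min})\setminus(S\times S)$ be closed. Suppose that the two abelian parts are isogenous at each geometric point of $Z$. Then $H^0_Z(\mathrm{IC}\boxtimes\mathrm{IC})=0$.*

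*Proof.* Let $i_a$ be the inclusion of a stratum. For an irreducible local system $\mathcal L$ on $S_a$, the perverse sheaf $r_{a*}\mathcal L[d_a]$ is semisimple. Consider the complexes on the stratum whose perverse constituents are all summands of such sheaves. This class is stable under cones, direct summands and duality.

By the description of the toroidal strata, it contains the restriction of the pushforward of $\mathbb Q_\ell$ from the toroidal compactification. By the decomposition theorem it contains $i_a^*\mathrm{IC}$, and by duality it contains $i_a^!\mathrm{IC}$.

Thus $i_a^!\mathrm{IC}$ is an iterated extension of summands of complexes $r_{a*}\mathcal L[d_a-j]$. Here $j\ge1$ for a boundary stratum, and $j=0$ for the open stratum.

Stratifying $Z$ reduces the lemma to the vanishing of the groups
$$H_W^{d_a+d_b-j-j'}(S_a\times S_b,\mathcal L\boxtimes\mathcal L'),\qquad j+j'\ge1,$$
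where $W$ is the preimage of $Z$. By Lemma 7.1, $2\operatorname{codim}W\ge d_a+d_b$. These groups therefore vanish by semipurity on the smooth variety $S_a\times S_b$. ∎

We now prove part 1 for Hodge type. Let $j:\mathscr S\to\mathscr S^{\min}$. Nearby cycles commute with $j_!$ and $j_*$ on the constant sheaf, by the normal crossings compactification and proper base change. They are also perverse exact. So they carry the intersection complex of the generic fibre to $\mathrm{IC}$. Inertia acts trivially on $\mathrm{IC}$, since it does so over $S$. Hence $IH^*$ is unramified and equals $H^*(S^{\min},\mathrm{IC})$.

On the generic fibre, a Hecke operator is given by a class in $H^0(\mathrm{IC}\boxtimes\mathrm{IC})$ with support in the compactified Hecke correspondence. Specialize this class [Va, §1.3]. The result induces the same operator, and restricts to the class of $\overline T_h$ on $S\times S$.

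It follows that $M(\mathrm{Frob})$ is induced by a class in $H^0_{Z'}(\mathrm{IC}\boxtimes\mathrm{IC})$. Here $Z'$ is a finite union of images, under the maps $1\times F^i$, of special fibres of closures of Hecke correspondences.

Isogenies extend to semi-abelian schemes over discrete valuation rings, and Frobenius is an isogeny. So the two abelian parts are isogenous at every geometric point of $Z'$. By Theorem A, the class with supports vanishes on $S\times S$. By Lemma 7.2 it is zero.

### Intersection cohomology for abelian type

The maps in §6 extend to finite maps of minimal compactifications in characteristic $0$. These maps and the geometric components are defined over the maximal unramified extension. Pullback along a finite surjective map is injective on rational intersection cohomology. Unramifiedness therefore passes from $G_1$ to $G_2$, and then to $G$.

Replace the cycle $D_G$ by the operator $M(\mathrm{Frob})$. Identity (6) becomes $D_G\circ f^*=f^*\circ D_{G'}$, and homogeneity is unchanged. The last two steps of §6 then apply as written and give $M(\mathrm{Frob})=0$. ∎

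## References

- [BR] D. Blasius, J. Rogawski, *Zeta functions of Shimura varieties*, in *Motives*, 1994.
- [Bü] O. Bültel, *The congruence relation in the non-PEL case*, J. reine angew. Math., 2002.
- [BW] O. Bültel, T. Wedhorn, *Congruence relations for Shimura varieties associated to some unitary groups*, J. Inst. Math. Jussieu, 2006.
- [CHZ] A. Caraiani, L. Hamann, M. Zhang, *Intersection cohomology of Igusa stacks*, arXiv:2607.25889.
- [De] P. Deligne, *Variétés de Shimura*, Corvallis proceedings, 1979.
- [DHKZ1], [DHKZ2] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties* I, II, arXiv:2408.01348, arXiv:2603.24921.
- [Dr] V. Drinfeld, *On the Lau group scheme*, arXiv:2307.06194.
- [FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, 1990.
- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
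- [GM] H. Gillet, W. Messing, *Cycle classes and Riemann–Roch for crystalline cohomology*, Duke Math. J., 1987.
- [Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, 1996.
- [Ki1] M. Kisin, *Integral models for Shimura varieties of abelian type*, JAMS, 2010.
- [Ki2] M. Kisin, *Mod p points on Shimura varieties of abelian type*, JAMS, 2017.
- [KM] W. Kim, K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma, 2016.
- [Ko] J.-S. Koskivirta, *Congruence relations for Shimura varieties associated with GU(n−1,1)*, Canad. J. Math., 2014.
- [KSZ] M. Kisin, S. W. Shin, Y. Zhu, *The stable trace formula for Shimura varieties of abelian type*, arXiv:2110.05381.
- [La] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, JAMS, 2018.
- [Le1] S. Y. Lee, *Eichler–Shimura relations for Shimura varieties of Hodge type*, arXiv:2006.11745.
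- [Le2] S. Y. Lee, *Semisimplicity of étale cohomology of certain Shimura varieties*, arXiv:2206.07283.
- [Li] H. Li, *Congruence relations of GSpin Shimura varieties*, arXiv:1812.11261.
- [LZ] Q. Lu, W. Zheng, *Categorical traces and a relative Lefschetz–Verdier formula*, Forum Math. Sigma, 2022.
- [Ma] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, arXiv:1211.1731.
- [MY] K. Madapusi, A. Youcis, *On canonicity for integral models of Shimura varieties with hyperspecial level*, arXiv:2604.06442.
- [Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ENS, 2018.
- [PR] G. Pappas, M. Rapoport, *p-adic shtukas and Shimura varieties*, arXiv:2106.08270.
- [Sc] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.
- [SGA4] M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*.
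- [Va] Y. Varshavsky, *Lefschetz–Verdier trace formula and a generalization of a theorem of Fujiwara*, GAFA, 2007.
- [vdH] T. van den Hove, *The stack of spherical Langlands parameters*, preprint.
- [We] T. Wedhorn, *Congruence relations on some Shimura varieties*, J. reine angew. Math., 2000.
- [Wu] Z. Wu, *S=T for Shimura varieties and moduli spaces of p-adic shtukas*, arXiv:2110.10350.
- [XZ1] L. Xiao, X. Zhu, *Cycles on Shimura varieties via geometric Satake*, arXiv:1707.05700.
- [XZ2] L. Xiao, X. Zhu, *On vector-valued twisted conjugate invariant functions on a group*, arXiv:1802.05299.
- [YZ] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, arXiv:2505.04329.
- [Zh1] X. Zhu, *Affine Grassmannians and the geometric Satake in mixed characteristic*, Ann. of Math., 2017.
- [Zh2] X. Zhu, *Arithmetic and geometric Langlands program*, arXiv:2504.07502.
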